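\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\Ga}{\mathbb{G}_{\mathrm{a}}}
\newcommand{\bF}{\mathbb{F}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\bK}{\mathbf{K}}
\newcommand{\vp}{\varphi}
\newcommand{\hh}{\hat{h}}
\newcommand{\hP}{h_{\mathbb{P}}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\trdeg}{trdeg}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\vol}{vol}

\title[Uniform Mordell--Lang for products of Drinfeld modules]
{Uniform Mordell--Lang for products of Drinfeld modules of arbitrary characteristic}
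\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove a uniform Mordell--Lang theorem for products of non-isotrivial Drinfeld modules. The factors may have
different ranks, and their characteristics may be generic or special. A subvariety meets a submodule of rank $s$
in at most $\exp(c(s+1)\log^6(s+2))$ cosets, where $c$ depends only on the coefficient ring, the number and ranks
of the factors, and the degree of the subvariety. The bound $c^{s+1}$ known for abelian varieties holds away from
cosets of algebraic subgroups, but we show that it is false in general: already for the Carlitz module the
exponent must be at least of order $s\log s$.
\end{abstract}

\maketitle

\section{Introduction}

Manin's proof of the Mordell conjecture over function fields \cite{Man} rests on homomorphisms from the jet spaces
of an abelian variety to the additive group. Buium used such characters to prove a geometric form of Lang's
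conjecture \cite{Bu92}, and his arithmetic jet spaces gave an explicit Manin--Mumford bound for curves
\cite{Bu96}. With applications of this kind as motivation, Borger and Saha \cite{BS} constructed differential
characters of Drinfeld modules. The present paper is about the Diophantine problem behind their work: to describe
the intersection of a subvariety with a submodule of finite rank, and to bound it.

For abelian varieties in characteristic zero there is a uniform answer, due to Dimitrov--Gao--Habegger \cite{DGH}
and K\"uhne \cite{Kuh} for curves and to Gao--Ge--K\"uhne \cite{GGK} in general. The intersection with a group of
rank $s$ is a union of at most $c^{s+1}$ cosets, where $c$ depends only on the ambient dimension and the degree.

For Drinfeld modules of generic characteristic, the qualitative statement was conjectured by Denis \cite{Den}; see
\cite{GT}, conjecture 2.4, for products of different modules. Scanlon \cite{Sca} proved the torsion case for powers
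of one module. Ghioca \cite{Gh05,Gh10} treated sufficiently general subvarieties when the module is not defined
over a field of transcendence degree one, and Ghioca--Tucker \cite{GT} treated finitely generated submodules of
rank one over global fields. In special characteristic, \cite{Gh05} deals with finitely generated submodules of a
power of one module, under additional hypotheses. Binyamini--Novikov--Saettone \cite{BNS} and Saettone \cite{Sae}
recently proved the torsion case in generic characteristic for products of modules of equal rank, and \cite{Sae}
covers all pure uniformizable Anderson modules. For factors of unequal rank, subgroups other than submodules must
be allowed \cite{Dem,BNS}.

We treat all ranks and all characteristics together, and we determine the growth of the bound in $s$ up to a power
of $\log s$ in the exponent.

\vspace{3mm}

Let $A$ be the ring of functions regular away from one closed point on a smooth projective curve over a finite
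field of characteristic $p$. Let $E_1,\dots,E_g$ be Drinfeld $A$-modules over an algebraically closed field $K$,
and put $E=E_1\times\dots\times E_g$. We call $E_i$ \emph{isotrivial} if it is isomorphic to a module defined over
a finite field. This never happens in generic characteristic. We call a connected algebraic subgroup of $E$
\emph{special} if it is stable under a map $(e_1,\dots,e_g)$, where each $e_i$ is an endomorphism of $E_i$ given
by a non-linear polynomial. Connected algebraic submodules are special. In generic characteristic the converse
holds unless the ratio of two distinct ranks is a power of $p$ (proposition~\ref{generic}). Put
	$$ \ell(s)=(s+1)\log^6(s+2). $$

\begin{theorem}\label{main}
Given $A$, $g$ and $D$, there is a constant $c$ with the following property. Let $E_1,\dots,E_g$ be non-isotrivial
Drinfeld $A$-modules of rank at most $D$ over any algebraically closed field $K$. Let $X\subseteq E$ be defined by
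equations of degree at most $D$, and let $\Gamma\subseteq E(K)$ be a submodule of rank at most $s$. Then
	$$ X(K)\cap\Gamma=\bigcup_{j=1}^N\big(\gamma_j+(B_j(K)\cap\Gamma)\big),\qquad N\leq\exp(c\,\ell(s)), $$
where $\gamma_j\in\Gamma$, the subgroups $B_j$ are special, and $\gamma_j+B_j\subseteq X$.
\end{theorem}

The module $\Gamma$ need not be finitely generated, and in special characteristic it may contain points of
unbounded inseparability. Isotrivial factors must be excluded, as Frobenius orbits on curves over a finite field
show. Taking $X$ to be the diagonal and $s=0$, we find that two non-isotrivial Drinfeld modules of bounded rank
either share a non-linear endomorphism or have a uniformly bounded number of common torsion points.

Away from additive subgroups, the bound has the same shape as for abelian varieties.

\begin{theorem}\label{nonlinear}
In the situation of theorem~\ref{main}, at most $c^{s+1}$ points of $X(K)\cap\Gamma$ lie on no coset, contained in
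$X$, of an algebraic subgroup of positive dimension. Here again $c$ depends only on $A$, $g$ and $D$.
\end{theorem}

On additive subgroups it does not.

\begin{theorem}\label{lower}
Let $C$ be the Carlitz $\bF_q[t]$-module over $\overline{\bF_q(\theta)}$, and let $X\subset C^2$ be the line
$y=\theta x$, which is not special. For infinitely many $s$ there is a submodule of rank at most $s$ containing at
least $(qs/4)^{s/4}$ points of $X$.
\end{theorem}

The proofs do not use differential characters. The part of the jets of a point is played by Frobenius twists of
several points. As in Vojta's method \cite{Voj}, we take points of $X$ which have nearly the same direction in
$\Gamma$ and very different heights. Twisting brings them to a common height. They then satisfy approximate linear
relations, whose coefficients are twisted Laurent series with infinite Galois monodromy. An auxiliary polynomial
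of low degree shows that $X$ contains a coset of a subgroup, and the monodromy produces a special one. No form of
Roth's lemma is needed. Points of small height are handled by interpolation determinants. Mumford's gap principle
fails along additive subgroups, and we replace it by an isoperimetric estimate, which is where the logarithms come
from.

Several ideas are borrowed. The monodromy is that of the $\infty$-adic representation of Drinfeld and Yu, studied
by Zywina \cite{Zyw}. We obtain uniformity from ultraproducts of fields with heights \cite{BDHS}, as Hultberg
\cite{Hul} and Lin--Lu--Yap \cite{LLY} do for height gaps on semiabelian and abelian varieties. Lemma~\ref{zhang}
is an elementary case of Zhang's inequality \cite{Zha}. The passage to fibres of small height is modelled on
Xie--Yuan \cite{XY}, and the use of a constant conormal vector is in the spirit of Pillay--Ziegler \cite{PZ}.

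Theorems~\ref{main} and~\ref{nonlinear} are proved in section~\ref{sec-main}, and the last section contains the
computation which gives theorem~\ref{lower}. Our argument gives no explicit value of $c$. We do not know whether
the exponent $6$ can be lowered to $1$, and we do not treat Anderson modules other than products.

\section{Notation}

Let $\bF$ be the algebraic closure of $\bF_p$. The letter $K$ denotes an algebraically closed field containing
$\bF$, and $\kappa$ an algebraically closed subfield. Let $\tau$ be the $p$-power Frobenius and put
$\sigma=\tau^{-1}$. The ring $K\{\tau\}$ of additive polynomials has a division ring of fractions $K(\tau)$, which
lies in the division ring $K((\sigma))$ of twisted Laurent series. For $f\in K((\sigma))$, we write $\deg f$ for
the degree in $\tau$, and $f^{(n)}=\tau^nf\tau^{-n}$ for the series obtained by raising the coefficients to the
power $p^n$.

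Algebraic subgroups of $\Ga^g$ are reduced. They are cut out by additive polynomials. If $B$ is connected, its
equations span a left $K(\tau)$-subspace $B^\perp\subseteq K(\tau)^g$ of dimension $g-\dim B$, and every subspace
arises from a unique $B$. For a suitable set $J$ of $\dim B$ indices, $B^\perp$ has a basis in echelon form
	\begin{equation}\label{echelon}
	x_i-\sum_{j\in J}f_{ij}x_j\qquad(i\notin J),\qquad f_{ij}\in K(\tau).
	\end{equation}

A \emph{system} is a diagonal matrix $\vp=\mathrm{diag}(\vp_1,\dots,\vp_g)$, where the $\vp_i\in K\{\tau\}$ are
monic of the same degree $r\geq1$ and none is defined over $\bF$. We put $q=p^r$, and make $K^g$ an
$\bF_p[t]$-module by letting $t$ act as $\vp$. Since $\vp_i\neq\tau^r$, the number of zeros of $\vp_i^N$ tends to
infinity with $N$.

Suppose that $K$ is the algebraic closure of a finitely generated transcendental extension of $\kappa$. The prime
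divisors on a polarized normal model give non-archimedean absolute values satisfying the product formula
(\cite{BG}, section 1.4). We write $\sum_v$ for the normalized weighted sum over the places of a large enough
finite extension. For a vector $a$, put $|a|_v=\max|a_i|_v$ and
	$$ h(a)=\sum_v\log^+|a|_v,\qquad \hP(a)=\sum_v\log|a|_v. $$
Then $h$ vanishes exactly on vectors over $\kappa$. Polynomials and matrices are measured by their coefficient
vectors, and linear subspaces by their Pl\"ucker vectors. By Gauss's lemma, $\hP$ is additive on products of
polynomials. So in one variable it is the sum of the heights of the roots.

The canonical height is $\hh=\sum_v\hh_v$, where $\hh_v(x)=\lim q^{-n}\log^+|\vp^nx|_v$. For a single coordinate
we use the corresponding $\vp_i$. Each $\hh_v$ is ultrametric and satisfies $\hh_v(\vp x)=q\hh_v(x)$. We have
$|\vp x|_v\leq\max(|\vp|_v,|x|_v)^q$, with equality if $|x|_v>|\vp|_v$. This gives the first of the estimates
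	\begin{equation}\label{compare}
	\big|\hh_v(x)-\log^+|x|_v\big|\leq\log|\vp|_v,\qquad |\vp^n|_v\leq|\vp|_v^{q^n},
	\end{equation}
and the second follows from $|\vp^{n+1}|_v\leq|\vp|_v|\vp^n|_v^q$.

\section{Twisted Laurent series and special subgroups}

\subsection{Conjugation to Frobenius}

\begin{lemma}\label{conj}
Let $f\in K((\sigma))$ have degree $n\neq0$. The equation $f\chi=\chi\tau^n$ has a solution of degree $0$. Any two
non-zero solutions differ on the right by an element of $\bF_{p^{|n|}}((\sigma))$. The coefficients of every
solution are algebraic over the field generated by those of $f$.
\end{lemma}

\begin{proof}
Inverting $f$, we may assume $n>0$. Comparing coefficients gives for each coefficient of $\chi$ a separable
equation of degree $p^n$ in terms of the earlier ones. The centralizer of $\tau^n$ is $\bF_{p^n}((\sigma))$.
\end{proof}

Fix a system $\vp$, and choose $\psi=\mathrm{diag}(\psi_i)\equiv1\bmod\sigma$ with $\vp\psi=\psi\tau^r$.

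\begin{lemma}\label{mono}
\begin{enumerate}
\item For any non-archimedean absolute value on $K$, the coefficients of $\psi$ are bounded by $|\vp|$.
\item Suppose $\vp_i$ is not defined over $\kappa$. Let $F\subset K$ be a finitely generated extension of $\kappa$
over which $\vp$ is defined. Then there is an automorphism $\gamma$ of $K$ over $F$ with $\gamma\psi=\psi\delta$,
where $\delta\equiv1\bmod\sigma$ is diagonal over $\bF_q[[\sigma]]$ and $\delta_i\neq1$.
\item In the situation of (2), no conjugate $f\vp_if^{-1}$ with $f\in K(\tau)^*$ is defined over $\kappa$.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $\vp_i=\sum a_k\tau^{r-k}$ and $\psi_i=\sum b_j\sigma^j$, with $a_0=b_0=1$ and $b_j=0$ for $j<0$. Then
	\begin{equation}\label{recur}
	\sum_{k=0}^ra_kb_{j-k}^{p^{r-k}}=b_j.
	\end{equation}

(1): Put $R=\max_{k\geq1}|a_k|^{1/(q-p^{r-k})}\leq|\vp|$. Induction on $j$ gives $|b_j|\leq1$ if $R\leq1$, and
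$|b_j|<R$ if $R>1$.

(2): The $b_j$ are separable over $F$, so by lemma~\ref{conj} it is enough to show that they do not all lie in
$F$. Suppose they do, and choose a discrete valuation of $F$ with $R>1$. Then $R'=\max|b_j|$ is attained and
$1\leq R'<R$. Hence $\mu=\max_k|a_k|R'^{p^{r-k}}$ exceeds $R'^q$. Let $k$ be the least index attaining $\mu$, and
$l$ the least index with $|b_l|=R'$. For $j=k+l$, one term of (\ref{recur}) has absolute value $\mu$ and all the
others are smaller. This is impossible.

(3): Otherwise $f\psi_i\in\kappa((\sigma))$ by lemma~\ref{conj}. This contradicts (2) for a field $F$ over which
$f$ is defined.
\end{proof}

\subsection{Two criteria}
Put $R_{ij}=K(\tau)\cap\psi_i\bF((\sigma))\psi_j^{-1}$. We call a connected subgroup $B$ \emph{$\vp$-special} if
the left $K((\sigma))$-span of $B^\perp\psi$ has a basis over $\bF((\sigma))$. By uniqueness of the echelon form,
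this means that $f_{ij}\in R_{ij}$ in (\ref{echelon}). Such a $B$ is defined over every algebraically closed field
of definition of $\vp$, because $\psi$ is.

\begin{proposition}\label{criterion}
Let $h:K\to\mathbb{R}_{\geq0}$ be a function with zero set $\kappa$ such that $h(a^p)=ph(a)$ and such that
$h(a\pm b)$, $h(ab)$, $h(a/b)$ are at most $h(a)+h(b)$. Suppose $\vp_j$ is not defined over $\kappa$. Let
$f\in K(\tau)$, and suppose that for all $N\geq0$ we can write
	$$ \vp_i^Nf\vp_j^{-N}=P_N^{-1}P_N',\qquad P_N,P'_N\in K\{\tau\},\quad P_N\text{ monic}, $$
where the coefficients of $P_N$ and $P_N'$ have height $O(p^{\deg P_N})$. Then $f\in R_{ij}$.
\end{proposition}

\begin{proof}
Assume $f\neq0$, and put $\tilde f=\psi_i^{-1}f\psi_j$. Multiplying $P_N$ and $P_N'$ on the left by
$\sigma^{\deg P_N}$ gives series of degrees $0$ and $\deg f$ with coefficients of bounded height. So each fixed
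coefficient of
	$$ \psi_i^{-1}P_N^{-1}P_N'\psi_j=\tilde f^{(rN)} $$
has height bounded in $N$. But this height is $q^N$ times the height of the coefficient of $\tilde f$. Therefore
$\tilde f\in\kappa((\sigma))$.

By lemma~\ref{mono}, choose $\gamma$ fixing $\kappa$ and $f$, with $\delta_j\neq1$. From $\gamma\tilde f=\tilde f$
we get $(\delta_i-1)\tilde f=\tilde f(\delta_j-1)$. Thus $\tilde f$ conjugates one element of $\bF((\sigma))$ of
non-zero degree to another, and lemma~\ref{conj} gives $\tilde f\in\bF((\sigma))$.
\end{proof}

\begin{proposition}\label{constant}
Suppose no $\vp_i$ is defined over $\kappa$. Let $\pi$ be a matrix over $K\{\tau\}$ with $\pi\psi u=0$ for some
non-zero column $u\in\kappa((\sigma))^g$. Then $\ker\pi$ contains a non-zero $\vp$-special subgroup.
\end{proposition}

\begin{proof}
Put $z=\psi u$, and define $B$ by $B^\perp=\{P\in K(\tau)^g:Pz=0\}$. Then $0\neq B\subseteq\ker\pi$. For
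$P\in K\{\tau\}^g$, the condition $Pz=0$ is a linear system in the coefficients of $P$, defined over the algebraic
closure of $\kappa(\vp)$. So we may take $K$ to be that field, and give it a height over $\kappa$.

Write $B^\perp$ as in (\ref{echelon}) and fix $i\notin J$. The series $\vp_j^Nz_j$ with $j\in J\cup\{i\}$ satisfy
exactly one left $K(\tau)$-linear relation up to scaling. Let $e$ be the least degree of such a relation over
$K\{\tau\}$. Since $\vp_j^Nz_j=\psi_j\tau^{rN}u_j$, lemma~\ref{mono}(1) bounds the coefficients of these series by
$|\vp|_v$. In the linear system for a relation of degree at most $e$, the column belonging to a coefficient of
$\tau^l$ is therefore bounded by $|\vp|_v^{p^l}$. Cramer's rule gives a relation with $\hP\leq2gp^eh(\vp)$. Scale
it so that its $i$-th entry $P_N$ is monic. Since $e-\deg P_N=\max(0,\max_j\deg f_{ij})$ is independent of $N$,
proposition~\ref{criterion} shows that $f_{ij}\in R_{ij}$.
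\end{proof}

\subsection{Endomorphisms}
Let $\End(\vp_i)$ be the centralizer of $\vp_i$ in $K\{\tau\}$. It is a finitely generated $\bF_p[t]$-module, and
its tensor product with $\bF_p((1/t))$ is a division algebra (\cite{Goss}, section 4.7).

The centralizer of $\vp_i$ in $K(\tau)$ is $\End(\vp_i)\otimes\bF_p(t)$. Indeed, let $f\neq0$ commute with
$\vp_i$, and let $P$ generate the left ideal of polynomials with $Pf\in K\{\tau\}$. This ideal contains $P\vp_i$,
so the zeros of $P$ form a finite $\bF_p[t]$-module. If the constant term of $\vp_i$ lies in $\bF$, then some
non-zero $a(\vp_i)$ is inseparable. If it does not, comparison of lowest terms in $K((\tau))$ shows that $f$ has
order $0$, and so $P$ is separable. In both cases some non-zero $a(\vp_i)$ is a left multiple of $P$, and then
$a(\vp_i)f\in\End(\vp_i)$.

\begin{proposition}\label{endo}
If $B$ is $\vp$-special, there are central elements $e_i\in\End(\vp_i)$ of positive degree such that
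$e_if_{ij}=f_{ij}e_j$ in (\ref{echelon}). In particular $B$ is stable under $(e_1,\dots,e_g)$.
\end{proposition}

\begin{proof}
The condition $R_{ij}\neq0$ is an equivalence relation on the indices, and its classes can be treated separately.
So assume there is one class, and choose non-zero $u_i\in R_{1i}$. Let $\Delta\subseteq R_{11}$ be the division
ring generated by the $u_if_{ij}u_j^{-1}$ and the rings $u_i\End(\vp_i)u_i^{-1}$. It is finitely generated. By
lemma~\ref{mono}(2) with $\kappa=\bF$, the ring $\psi_1^{-1}\Delta\psi_1$ commutes with a non-zero $\delta_1-1$.
So $\Delta$ embeds in some $\bF_{p^n}((\sigma))$ and satisfies a polynomial identity. By Kaplansky's theorem
\cite{Kap}, such a division ring has finite dimension over its centre $Z$.

Put $Z_i=u_i^{-1}Zu_i$. The field $F_i=Z_i(\vp_i)$ lies in $\End(\vp_i)\otimes\bF_p(t)$. Hence it is a global
field, finite over $Z_i$, and the place defined by $\deg$ is the only pole of $\vp_i$. Let $\hat Z$ be the closure
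of $Z$ in $K((\sigma))$. The algebra $\Delta\otimes_Z\hat Z$ is simple, so it embeds in $K((\sigma))$ and has no
zero divisors. It follows that $\deg$ is the only place of $F_i$ above its restriction to $Z_i$.

Choose a non-constant $z\in Z$ whose only pole is $\deg$. Then $u_i^{-1}zu_i$ lies in the integral closure of
$\bF_p[\vp_i]$ in $F_i$, in which $F_i\cap\End(\vp_i)$ has finite index. After replacing $z$ by a suitable
non-constant polynomial in $z$, we can take $e_i=u_i^{-1}zu_i$.
\end{proof}

\begin{proposition}\label{generic}
Suppose the $E_i$ have the same injective structure map $\iota:A\to K$, and that no ratio of two distinct ranks is
a power of $p$. Then every special subgroup of $E$ is an $A$-submodule.
\end{proposition}

\begin{proof}
Stability under $(e_i)$ means that $e_if_{ij}=f_{ij}e_j$. Conjugate by the formal exponentials of the $E_i$ in
$K((\tau))$. Each $a\in A$ becomes the scalar $\iota(a)$. The centralizer of a transcendental scalar is $K$, so
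$e_i$ becomes a scalar, again transcendental. A non-zero $f_{ij}$ therefore becomes a monomial $c\tau^m$, and
conjugation by it takes $\iota(a)$ to $\iota(a)^{p^m}$. Comparing degrees in $K(\tau)$ gives
$\rk E_j=p^m\rk E_i$. So $m=0$ and $f_{ij}$ is $A$-linear.
\end{proof}

\section{Ultraproducts and heights}

Take a sequence of fields, each the algebraic closure of a finitely generated transcendental extension of $\bF$
and each with a height over $\bF$. Over each take a system, with $g$ and $r$ fixed. Let $\bK$, $\vp$ and $\psi$ be
the ultraproducts for a non-principal ultrafilter, taken coefficient by coefficient. The heights now have values
in the hyperreal numbers, and $h$ vanishes exactly on the ultrapower ${}^*\bF$. No $\vp_i$ is defined over
${}^*\bF$. Conversely, every system over $\bK$ with this property arises in this way.

A set is \emph{internal} if it is an ultraproduct of sets, and \emph{hyperfinite} if these sets are finite. We use
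\emph{saturation}: countably many internal conditions on countably many variables have a common solution if every
finite subfamily does. In particular an infinite internal set is uncountable, and an internal condition which
holds for all positive integers holds for some infinite one. Polynomials and varieties over $\bK$ have their
ordinary meaning. For hyperreal numbers, $a=O(b)$ means that $a/b$ is finite, and $a=o(b)$ that it is
infinitesimal.

For a hyperreal $\lambda>0$, we have algebraically closed fields
	$$ L(\lambda)=\{a\in\bK:h(a)=O(\lambda)\},\qquad L_0(\lambda)=\{a\in\bK:h(a)=o(\lambda)\}. $$
To work \emph{at scale $\lambda$} means to write $L$ and $L_0$ for these fields, and to replace $h$, $\hP$, $\hh$
by the real numbers nearest to $h/\lambda$, $\hP/\lambda$, $\hh/\lambda$. Linear inequalities between heights
which hold in all the factors remain true at scale $\lambda$.

\section{Points of small height}

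In this section we work at scale $h(\vp)$, so that $|\hh-h|\leq1$. Some $\vp_i$ is not defined over $L_0$, and we
assume that $\vp_1$ is not. Let $G_i\subset L$ be the infinite group of points with $\hh=0$ for $\vp_i$. A point
is \emph{small} if its coordinates lie in the corresponding $G_i$. We will prove the following.

\begin{theorem}\label{small}
Let $Z\subseteq\Ga^g$ be an irreducible variety over $\bK$ on which no coordinate is constant. If small points are
dense in $Z$, then the stabilizer of $Z$ contains a non-zero $\vp$-special subgroup.
\end{theorem}

\subsection{Interpolation determinants}

\begin{lemma}\label{zhang}
If $F\in L[x_1,\dots,x_n]$ is irreducible and its zeros of height at most $C$ are dense in its zero set, then
$\hP(F)\leq nC\deg F$.
\end{lemma}

\begin{proof}
Put $D=\deg F$. By Gauss's lemma, the space of multiples of $F$ of degree at most $M$ has height
$\binom{M-D+n}{n}\hP(F)$. It is the common kernel of the evaluations at $\binom{M+n}{n}-\binom{M-D+n}{n}$ of the
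given zeros, and each evaluation has height at most $MC$. Let $M\to\infty$.
\end{proof}

\begin{lemma}\label{average}
Let $x=(x_1,\dots,x_d)$ and $w$ be distinct coordinates of $\Ga^g$. Let $F\in L[x,w]$ be irreducible and involve
$w$, and suppose its small zeros are dense in its zero set.
\begin{enumerate}
\item There is a $C$ such that for each $N$, and for $\xi\in\bF^d$ outside a proper closed set, the mean of
$\sum_{F(x,w)=0}\hh(w)$ over $x\in\vp^{-N}(\xi)$ is at most $Cq^{-N}$.
\item If $d=1$ and $F$ involves $x$, the roots of its leading coefficient in $x$ are small.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $F_N(\xi,\eta)$ be the norm of $F$ under $\vp^N$, that is, the product of its values over
$\vp^{-N}(\xi,\eta)$ with multiplicities. It has degree $q^{Nd}\deg F$. Its zero set is the image of that of $F$,
so it is irreducible and has dense small points. By lemma~\ref{zhang}, $\hP(F_N)=O(q^{Nd})$.

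If $\xi\in\bF^d$ and $F_N(\xi,\cdot)\neq0$, the same bound holds for $F_N(\xi,\cdot)$. The roots of this
polynomial are the $\vp^Nw$ with $F(x,w)=0$ and $\vp^Nx=\xi$, which gives (1). In (2), the leading coefficient of
$F_N$ in $\xi$ vanishes to order at least $q^N$ at $\vp^N\beta$ for each root $\beta$ in question. So
$h(\vp^N\beta)$ is bounded.
\end{proof}

The next lemma takes the place of an equidistribution theorem.

\begin{lemma}\label{equi}
Fix a coordinate. For each real $\eps>0$ there is a real $\delta>0$ such that, if $S\subset L^*$ has
$n\geq1/\delta$ elements and $\sum_S\hh(x)\leq\delta n$, then $h(\prod_Sx)\leq\eps n$.
\end{lemma}

\begin{proof}
Fix $N$ and put $Q=q^N$. For $m=m_0+Qm_1$ with $0\leq m_0<Q$, the polynomial $e_m=x^{m_0}(\vp^Nx)^{m_1}$ is monic
of degree $m$. For $0\leq k\leq n$, let $\Delta_k$ be the determinant whose columns are indexed by
$e_0,\dots,e_{n+k-1}$, and whose rows are the values at the points of $S$ and the coefficients of
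$1,x,\dots,x^{k-1}$. Replacing $e_m$ by $x^m$ shows that $\Delta_k=\pm(\prod_Sx)^k\Delta_0\neq0$.

The row of values at $x$ has height at most $Q(\hh(x)+1)+(2n/Q)(Q\hh(x)+1)$. If $\delta$ is small in terms of $Q$,
these heights add up to at most $3n^2/Q$. Each $e_m$ is bounded by $1$ on the disc $|x|_v\leq|\vp|_v^{-N}$, so
each row of coefficients has height at most $Nk$. Therefore
	$$ k\,h\Big(\prod_Sx\Big)\leq h(\Delta_k)+h(\Delta_0)\leq6n^2/Q+Nk^2. $$
For $k=\lceil n/\sqrt Q\rceil$ we get $h(\prod_Sx)\leq(6+2N)n/\sqrt Q$. Now take $N$ large.
\end{proof}

\subsection{Plane curves}

\begin{lemma}\label{nonconst}
If $P\in L[x]$ maps all but finitely many points of $G_1$ into $L_0$, then $P$ is constant.
\end{lemma}

\begin{proof}
Take a counterexample of least degree. For $a\in G_1$, the polynomial $P(x+a)-P(x)$ has the same property and
smaller degree, so it is a constant in $L_0$. Hence $P_0=P-P(0)$ is additive and $P_0(G_1)\subseteq L_0$. The
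image of $(P_0,P_0\vp_1)$ is then a connected subgroup of dimension one with infinitely many $L_0$-points. So it
is defined over $L_0$, and $P_0\vp_1P_0^{-1}\in L_0(\tau)$. This contradicts lemma~\ref{mono}(3).
\end{proof}

\begin{lemma}\label{integral}
Let $F\in L[x,w]$ be irreducible, involve both variables, and have infinitely many zeros in $G_1\times G_j$. Then
for each $a\in G_1$ the roots of $F(a,w)$ lie in $G_j$. The leading coefficients of $F$ in $x$ and in $w$ are
constants, and their ratio lies in $L_0$.
\end{lemma}

\begin{proof}
Write $F(a,w)=\alpha\prod(w-w_i)$, and let $b(w)=\beta\prod(w-\beta_k)$ be the leading coefficient of $F$ in $x$.
With multiplicities, we have
	\begin{equation}\label{rational}
	\prod_{\vp^Nw=\eta}\frac{F(a,w)}{b(w)}
	=\pm(\alpha/\beta)^{q^N}\frac{\prod(\eta-\vp^Nw_i)}{\prod(\eta-\vp^N\beta_k)}.
	\end{equation}
The left side is the product of $a-x$ over the $q^N\deg_xF$ roots of $\prod_{\vp^Nw=\eta}F(x,w)$. Up to a scalar,
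this last polynomial is a power of an irreducible polynomial in $(x,\eta)$. So for all but finitely many
$\eta\in\bF$ its roots have a common multiplicity and differ from $a$. There are at least $|\ker\vp_j^N|/\deg F$
distinct roots. By lemma~\ref{average}(1), with the variables exchanged, their mean canonical height is
$O(q^{-N})$. Lemma~\ref{equi} now shows that (\ref{rational}) has height at most $\eps_Nq^N$ for these $\eta$,
where $\eps_N\to0$.

The rational function (\ref{rational}) has bounded degree. By lemma~\ref{zhang} applied to its graph, its leading
coefficient and its zeros have height $O(\eps_Nq^N)$. Hence $\alpha/\beta\in L_0$. Each $\vp^Nw_i$ is either such
a zero or equal to some $\vp^N\beta_k$, and $\beta_k$ is small by lemma~\ref{average}(2). Hence $w_i\in G_j$.

For almost all $a$, the number $\alpha$ is the value at $a$ of the leading coefficient of $F$ in $w$. By
lemma~\ref{nonconst} this coefficient is constant, say equal to $1$. If $\vp_j$ were defined over $L_0$, we would
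have $G_j=L_0$, and lemma~\ref{nonconst} applied to the other coefficients would show that $F$ does not involve
$x$. So $\vp_j$ is not defined over $L_0$, and by symmetry $b$ is constant.
\end{proof}

\begin{proposition}\label{curves}
A curve $F=0$ as in lemma~\ref{integral} is a coset of a connected subgroup $w=fx$ with $f\in R_{j1}$.
\end{proposition}

\begin{proof}
Make $F$ monic in $w$, with roots $w_i(x)$, and put
	$$ \Phi(a,x,y)=\prod_{i,k}\big(y-w_i(x+a)+w_k(x)\big)\in L[a,x,y]. $$
Let $c(a,y)$ be its leading coefficient in $x$. Since $y$ divides $\Phi(0,x,y)$, we have $c(0,0)=0$.

Let $a\in G_1$. The irreducible factors of $\Phi(a,x,y)$ can be taken monic in $y$, and by lemma~\ref{integral}
each has infinitely many zeros in $G_1\times G_j$. If one of them is $y-b$, then $(a,b)$ stabilizes the curve.
Otherwise lemma~\ref{integral} applies to all of them, and the leading coefficient of $\Phi(a,x,y)$ in $x$ lies in
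$L_0$. If the stabilizer were finite, $c(a,y)$ would thus be a constant in $L_0$ for almost all $a\in G_1$. By
lemma~\ref{nonconst}, $c$ would be a non-zero constant, which it is not.

So the curve is a coset of a connected subgroup $H$, say $w=fx$, and $H$ has infinitely many small points. The
same is true of $\vp^NH$. Its irreducible equation is $P_N(w)=P_N'(x)$, with $P_N$ monic and
$P_N^{-1}P_N'=\vp_j^Nf\vp_1^{-N}$. The total degree of this equation is $O(p^{\deg P_N})$. Apply
lemma~\ref{zhang} and proposition~\ref{criterion}.
\end{proof}

\begin{proof}[Proof of theorem~\ref{small}]
The variety $Z$ is defined over $L$. Let $\kappa\subset L$ be a countable algebraically closed field of definition
of $Z$ and $\vp$. We may assume that $x=(x_1,\dots,x_d)$ is a transcendence basis on $Z$.

Take a real $\eps>0$ and a non-zero $P\in\kappa[x]$ such that $Z$ has a point above every $x$ with $P(x)\neq0$.
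Apply lemma~\ref{average}(1) to the relation between $x$ and each remaining coordinate. For large $N$ and suitable
$\xi$, at least half of the points $x$ of the grid $\vp^{-N}(\xi)$ satisfy $P(x)\neq0$ and lie below a point of
$Z$ with $\hh\leq\eps$. The same is then true on some line of the grid parallel to the first axis.

By saturation there are infinitely many small points of $Z$, each generic over $\kappa$, which have the same
coordinates $x_2,\dots,x_d$ and distinct coordinates $x_1$. They lie in a generic fibre of $Z\to\Ga^{d-1}$, so
infinitely many of them lie on one irreducible curve in $Z$. Apply proposition~\ref{curves} to $(x_1,x_j)$ for
each other non-constant coordinate $x_j$ on this curve. We find that the curve is $z+B$, where $B$ is
$\vp$-special and $z$ is one of our points. Since $B$ is defined over $\kappa$ and $z$ is generic, $Z+B=Z$.
\end{proof}

\section{Frobenius twists and points of large height}

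Fix $\xi\in\bK^g$, put $\lambda=\hh(\xi)$, and assume that $\lambda>0$ and $h(\vp)=o(\lambda)$.

\begin{theorem}\label{large}
Let $\cN\subseteq{}^*\mathbb{N}$ be an infinite internal set. For $n\in\cN$, let $X_n\subseteq\Ga^g$ be a closed
set defined over $L_0(q^n\lambda)$, and let $x_n\in X_n$ satisfy $\hh(x_n-\vp^n\xi)=o(q^n\lambda)$. Then
$x_n+B\subseteq X_n$ for some $n\in\cN$ and some non-zero $\vp$-special subgroup $B$.
\end{theorem}

\subsection{Approximate linear relations}
We work at scale $\lambda$, so that $h(\xi)=1$. For a matrix $\alpha=\sum\alpha_i\sigma^i$ over $L_0((\sigma))$,
put $[\alpha]_N=\sum_{i<N}\alpha_i\sigma^i$. If $\alpha$ has $g$ columns and $w$ is a vector over $L$, write
$w\sim\alpha$ when
	$$ h(w-[\alpha]_N\xi)\to0\quad\text{as }N\to\infty. $$
For any finite sum $\beta$ over $L_0$, the ultrametric inequality gives $h(\beta y)\leq p^{\deg\beta}h(y)$. It
follows that $\sim$ respects addition and left multiplication by $L_0\{\tau,\sigma\}$, and that $w\sim\alpha$
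implies $h(w)\leq p^{\deg\alpha}$.

\begin{proposition}\label{ax}
Suppose $w\sim\alpha$. Let $\cM\subset L/L_0$ be the $L_0\{\tau\}$-module generated by the coordinates of $w$.
Then $\rk\cM\leq\trdeg_{L_0}L_0(w)+g$.
\end{proposition}

\begin{proof}
Write $n$ for the rank and $d$ for the transcendence degree, and suppose $n-d>g$. The module $L/L_0$ is torsion
free. Let $\cM'$ consist of the $y\in L_0(w)/L_0$ with $\tau^ey\in\cM$ for some $e$.

We first show that $\cM'$ is finitely generated. Lift a basis of $\cM$ to $z\in L^n$, and let $Z$ be the locus of
$z$ over $L_0$. It lies in no coset of a proper subgroup, so the sum map $Z^m\to\Ga^n$ is dominant for some $m$.
The purely inseparable closure of $L_0(\Ga^n)$ in $L_0(Z^m)$ has finite exponent $e_0$. If $P\in L_0\{\tau\}^n$
and $P(z)$ is a $p^e$-th power in $L_0(z)$ with $e\geq e_0$, then by additivity $P$ becomes a $p^e$-th power on
$Z^m$. So $P\in\tau^{e-e_0}L_0\{\tau\}^n$. This shows that $\tau^{e_0}\cM'\subseteq\cM$, as required.

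Now let $z\in L^n$ lift a basis of $\cM'$ instead. Then $L_0(z)=L_0(w)$, and no non-trivial $L_0$-linear
combination of the $z_i$ is a $p$-th power in this field. Hence
	\begin{equation}\label{indep}
	dz_1,\dots,dz_n\in\Omega_{L_0(z)/L_0}\text{ are linearly independent over }L_0.
	\end{equation}
We have $z\sim\alpha'$ for some $\alpha'$. The left $L_0[[\sigma]]$-module generated by the rows of $\alpha'$ has
a basis consisting of $k\leq g$ of these rows. So we can write $z=(z',z'')$, with $z'\in L^k$, and find a matrix
$\beta$ over $L_0[[\sigma]]$ such that $h(z''-[\beta]_Nz')=O(p^{-N})$.

For $N\geq1$, choose $a\in L^k$ with $\tau^Na+a=z'$, and put
	$$ b=z''-[\beta]_N\tau^Na=z''-[\beta]_Nz'+[\beta]_Na. $$
Then $h(a,b)=O(p^{-N})$. The point $a$ is separable over $L_0(z)$, and $d(a,b)=dz$.

Give the coordinates of $a$ weight $p^{-N}$ and those of $z$ weight $1$. A monomial of degree at most $\delta$ in
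$(a,b)$ has weight at most $\delta$. Using $a_i^{p^N}=z'_i-a_i$, we can write it as $\sum_\mu a^\mu P_\mu(z)$,
with all $\mu_i<p^N$ and $\deg P_\mu\leq\delta$. These monomials therefore span an $L_0$-space of dimension
$O(p^{Nk}\delta^d)$. There are at least $\delta^n/n!$ of them. So some non-zero polynomial $F$ over $L_0$ of
degree $O(p^{Nk/(n-d)})$ vanishes at $(a,b)$.

Take $F$ of least degree. It is not a $p$-th power, so its gradient $\omega$ at $(a,b)$ is non-zero. We have
	$$ \sum\omega_i\,dz_i=0,\qquad h(\omega)\leq\deg F\cdot h(a,b)=O(p^{Nk/(n-d)-N}), $$
and the bound tends to $0$. The first condition defines a linear subspace of $\bK^n$ which does not depend on $N$.
By saturation it contains a non-zero vector over $L_0$. This contradicts (\ref{indep}).
\end{proof}

\subsection{Proof of theorem~\ref{large}}
The rows $\alpha$ with $0\sim\alpha$ form a closed left $L_0\{\tau,\sigma\}$-module, and hence a left
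$L_0((\sigma))$-subspace. It is proper because $h(\xi)\neq0$. So there is a non-zero $u\in L_0((\sigma))^g$ such
that
	\begin{equation}\label{annihilate}
	0\sim\alpha\quad\Longrightarrow\quad\alpha\psi u=0.
	\end{equation}
In each factor of the ultraproduct we have $\sigma^{rn}\vp^n=\psi^{(-rn)}\psi^{-1}$. By (\ref{compare}) the
coefficients of this operator are bounded by $|\vp|_v$. Its terms from $\sigma^N$ onwards therefore send $\xi$ to
a point of height at most $p^{-N}$, at scale $\lambda$. So
	\begin{equation}\label{twist}
	\sigma^{rn}x_n\sim\psi^{(-rn)}\psi^{-1}\qquad(n\in\cN).
	\end{equation}

We choose $n_1,\dots,n_{g+1}\in\cN$ in turn, and put $w_i=\sigma^{rn_i}x_{n_i}$ and $\Psi_i=\psi^{(-rn_i)}$. Let
$\kappa_i$ be the countable algebraically closed field generated by the coefficients of
$u,\Psi_1,\dots,\Psi_{i-1}$. The twists of each $\vp_l$ have distinct heights, and $\cN$ is uncountable. So we can
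choose $n_i$ such that no diagonal entry of $\vp^{(-rn_i)}$ is defined over $\kappa_i$.

Let $\cP_i$ be the finitely generated module of rows $(P_1,\dots,P_i)\in L_0\{\tau\}^{gi}$ with
$\sum P_lw_l\in L_0$. Let $B_i\subseteq\Ga^g$ be the common kernel of their last blocks $P_i$. By
(\ref{annihilate}) and (\ref{twist}), each such row satisfies $\sum P_l\Psi_lu=0$. Apply lemma~\ref{mono}(2) at a
non-zero coordinate of $u$. It gives an automorphism which fixes $\kappa_i$ and a set of generators of $\cP_i$,
and which sends $\Psi_i$ to $\Psi_i\delta$ with $(\delta-1)u\neq0$. Subtracting, we get
	$$ P_i\Psi_i(\delta-1)u=0. $$
By proposition~\ref{constant}, $B_i$ contains a non-zero $\vp^{(-rn_i)}$-special subgroup.

Let $Y_i$ be the locus of $w_i$ over the algebraic closure of $L_0(w_1,\dots,w_{i-1})$. It is contained both in
$w_i+B_i$ and in $\sigma^{rn_i}X_{n_i}$, since the latter is defined over $L_0$. For $w=(w_1,\dots,w_{g+1})$, the
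rank in proposition~\ref{ax} is $\sum\dim B_i$ and the transcendence degree is $\sum\dim Y_i$. Therefore
$\dim Y_i=\dim B_i$ for some $i$, and $Y_i$ is the component of $w_i+B_i$ through $w_i$. Applying the field
automorphism $\tau^{rn_i}$ of $\bK$ completes the proof. \qed

\section{Points near a subgroup---upper bounds}

In this section there is no ultraproduct: $K$ has a height over $\bF$, and $\vp$ is a system over $K$. Let $\pi$
be a matrix over $K\{\tau\}$ with $g$ columns and entries of degree at most $d$. Put $\tilde\pi=\sigma^d\pi\psi$.
We assume that for some integer $j_*\geq1$,
	\begin{equation}\label{hyp}
	u\in\bF[[\sigma]]^g,\quad\tilde\pi u\equiv0\bmod\sigma^{j_*}\quad\Longrightarrow\quad u\equiv0\bmod\sigma.
	\end{equation}
Dividing on the right by powers of $\sigma$, we see that a solution over $\bF$ modulo $\sigma^{j+j_*}$ vanishes
modulo $\sigma^j$.

\subsection{An isoperimetric estimate}
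The following lemma is a variant of the edge-isoperimetric inequality for the cube.

\begin{lemma}\label{iso}
If $S$ is a finite subset of a $\mathbb{Q}$-vector space and $\alpha\neq0$, then
	$$ \sum_{n\in\bZ}|S\cap(S+p^n\alpha)|\leq2|S|\log_2|S|. $$
\end{lemma}

\begin{proof}
We use induction on $|S|$, the case $|S|\leq1$ being trivial. We may assume that $S$ lies in one coset of
$\bZ[1/p]\alpha$. After translating and scaling, $\alpha=1$, $S\subset\bZ$, and $S$ meets at least two classes
modulo $p$. Let $S_c$ be the parts of $S$ in these classes. The term $n=0$ is at most $2(|S|-\max|S_c|)$, and the
other terms count pairs within one part. Every part but the largest has at most $|S|/2$ elements, and the bound
follows.
\end{proof}

In the next proposition we write series as $u=\sum\sigma^iu_i$, and call the coordinates of the $u_i$ the
\emph{entries} of $u$. A congruence $\tilde\pi u\equiv0\bmod\sigma^j$ is a $K$-linear system in $gj$ entries.
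Replacing $\tilde\pi$ by $\tilde\pi^{(n)}$ raises its coefficients to the power $p^n$.

\begin{proposition}\label{comb}
Let $\cU\subset K$ be an $\bF_p$-space of dimension at most $m\leq2^k$, where $k\geq1$, and put $j=r+kj_*$.
Consider the solutions of $\tilde\pi^{(n)}u\equiv0\bmod\sigma^j$ with entries in $\cU$, and let $\mu_n$ be the
$\bF_p$-dimension of their image modulo $\sigma^r$. Then $\sum_{n\in\bZ}\mu_n\leq2k^2(gj)^3m$.
\end{proposition}

\begin{proof}
Put $V_0=\bF\cU$. For $1\leq i\leq k$, let $V_i$ be an $\bF$-subspace of $V_0$ which maximizes
$\dim_{\bF_p}(\cU\cap V)-2^i\dim_\bF V$. We can take $V_k=0$. Comparing $V_i$ with $0$ and with $V_i+\bF U$ gives
	\begin{equation}\label{slopes}
	\dim_\bF V_i\leq2^{-i}m,\qquad\dim_{\bF_p}U/(U\cap V_i)\leq2^i\dim_\bF\bF U
	\end{equation}
for every $\bF_p$-subspace $U\subseteq\cU$. Both inequalities also hold for $i=0$.

Put $j_i=j-ij_*$. Let $S_{n,i}$ be the space of solutions modulo $\sigma^{j_i}$ with entries in $\cU\cap V_i$, and
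let $\mu_{n,i}$ be the dimension of its image modulo $\sigma^r$. Thus $\mu_{n,0}=\mu_n$ and $\mu_{n,k}=0$. For
$i<k$, let $d_{n,i}$ be the dimension of the entrywise $\bF$-span of its image modulo $\sigma^{j_{i+1}}$. Applying
(\ref{slopes}) to each entry of this image gives
	\begin{equation}\label{descent}
	\mu_{n,i}\leq\mu_{n,i+1}+2^{i+1}gj\,d_{n,i}.
	\end{equation}

To bound $d_{n,i}$, choose a valuation $\nu$ of $K$ with residue field $\bF$. On the non-zero elements of a
finite-dimensional $\bF$-subspace, $\nu$ takes as many values as the dimension. The system
$\tilde\pi u\equiv0\bmod\sigma^{j_i}$ has the same solutions over $\bF$ as a single linear combination of its
equations: take as multipliers the powers of an element of large valuation. Write this combination as
$\sum_a\lambda_a\chi_a(u)$, with at most $gj$ terms, where the $\chi_a$ are linear forms over $\bF$ and the values
$\nu_a=\nu(\lambda_a)$ are distinct. By (\ref{hyp}), the entries of $u$ modulo $\sigma^{j_{i+1}}$ are
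$\bF$-linear combinations of the $\chi_a(u)$. The same holds after twisting. So $d_{n,i}$ is at most the dimension
of the kernel of the map $(y_a)\mapsto\sum\lambda_a^{p^n}y_a$ on tuples from $V_i$.

Put $S=\nu(V_i\setminus0)$. The image of this map has dimension at least $|\bigcup_a(S+p^n\nu_a)|$. Therefore
	$$ d_{n,i}\leq\sum_{a<b}\big|S\cap\big(S+p^n(\nu_a-\nu_b)\big)\big|, $$
and lemma~\ref{iso} gives $\sum_nd_{n,i}\leq(gj)^2k2^{-i}m$. Now sum (\ref{descent}) over $n$ and $i$.
\end{proof}

\subsection{Coverings}
Let $\Gamma\subset K^g$ be an $\bF_p[t]$-module of rank at most $s$. Enlarging it, we assume that it is divisible.
Each $\hh_v^{1/r}$ is an ultrametric seminorm on $\Gamma\otimes\bF_p(t)$, where $|t|=p$, and extends to
$\Gamma\otimes\bF_p((1/t))$. Let $W$ be the quotient of this space by the subspace on which $\hh$ vanishes. The
image of $\Gamma$ is dense in $W$. We measure diameters in $\Gamma$ and $W$ by $\hh(x-x')$.

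\begin{lemma}\label{cover}
For $M\geq1$, a subset of $W$ of diameter at most $\rho$ is a union of at most $(8pM)^s$ sets of diameter at most
$\rho/M$.
\end{lemma}

\begin{proof}
Take a maximal family of its points with mutual distances greater than $\rho/2M$. The balls of radius $\rho/4M$
around them are disjoint and lie in a ball of radius $2\rho$. Multiplying a radius by $q$ multiplies the Haar
measure by $p^{\dim W}$.
\end{proof}

\begin{theorem}\label{linear}
Assume (\ref{hyp}), and let $\rho\geq h(\vp)+h(\pi)$. Let $\Sigma\subset\Gamma$ be a finite set with
$h(\pi(x-x'))\leq\rho$ for all $x,x'\in\Sigma$. Then $\Sigma$ is a union of at most $\exp(C\ell(s))$ sets of
diameter at most $\rho$, where $C$ depends only on $q$, $g$ and $j_*$.
\end{theorem}

\begin{proof}
We may assume $s=\dim W\geq1$. Let $k\geq1$ be least with $gs(r+kj_*)\leq2^k$, and put $j=r+kj_*$ and $m=gsj$.
Then $k$ and $j$ are $O(\log(s+2))$. Put $\eps_v=\log|\vp|_v+\log^+|\pi|_v$, so that $\sum\eps_v\leq\rho$.

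\emph{Step 1: an extremal lattice.} For an $\bF_p[[1/t]]$-lattice $\cL\subset W$, put $\cH_v=\max_\cL\hh_v$ and
$\cH(\cL)=\sum_v\cH_v$. The quantity $\cH(\cL)\vol(\cL)^{-r/s}$ is unchanged under $\cL\mapsto t\cL$. It has a
minimum, because the compact set $\{\hh\leq1\}$ contains only finitely many lattices of volume above a given
positive bound. Choose a minimizing $\cL$ with
	\begin{equation}\label{normalize}
	10smp^j\rho<\cH(\cL)\leq10qsmp^j\rho.
	\end{equation}
If $\gamma\in\cL\setminus t^{-1}\cL$, then adjoining $t\gamma$ multiplies the volume by $p$. So it multiplies
$\cH(\cL)$ by at least $q^{1/s}\geq1+1/(2s)$, and therefore
	\begin{equation}\label{extremal}
	\sum_v\max\big(0,\hh_v(t\gamma)-\cH_v\big)>5mp^j\rho.
	\end{equation}
Choose $\gamma_1,\dots,\gamma_s\in\Gamma$ which give a basis of $\cL$, and put
$z=(\gamma_1,\dots,\gamma_s)\in K^{gs}$.

\emph{Step 2: the relations.} Let $x\in\Sigma-\Sigma$ map to $t^n\cL\setminus t^{n-1}\cL$, with $n\geq j$. Write
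$x=\sum a_l(\vp)\gamma_l+y$, where $a_l\in\bF_p[t]$ has degree at most $n$ and $y$ maps to $\cL$. Put
	$$ P_x=\sigma^{rn+d}\pi\cdot\big(a_1(\vp),\dots,a_s(\vp)\big). $$
This is a matrix over $K\{\sigma\}$ with $\log^+|P_x|_v\leq\eps_v$, by (\ref{compare}), and
$P_xz=\sigma^{rn+d}(\pi x-\pi y)$. Let $P$ be a row of $\sigma^iP_x$, for $0\leq i<j$, with its terms from
$\sigma^j$ onwards removed. Estimating these terms and $\pi y$ by (\ref{compare}), we get
	\begin{equation}\label{relation}
	\log^+|Pz|_v\leq p^{-j}\cH_v+2\eps_v+\log^+|\pi x|_v.
	\end{equation}
Let $\cP$ be the $K$-span of all these rows, for all such $x$, in the $m$-dimensional space
$\bigoplus_{i<j}K^{gs}\sigma^i$.

For non-zero $c\in\bF_p^s$, let $T_c$ be the matrix $(c_1I_g,\dots,c_sI_g)$, and put $\gamma=T_cz$. We claim that
some row of $\sigma^{j-r}T_c$ is not in $\cP$. Suppose otherwise, and express these rows in a basis of $\cP$
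chosen among the rows $P$. By Cramer's rule, the coefficients have $\log^+|\cdot|_v\leq m\eps_v-\log|\Delta|_v$
for one non-zero minor $\Delta$. By (\ref{relation}) and the product formula,
	$$ p^{r-j}\log^+|\gamma|_v\leq p^{-j}\cH_v+\eps'_v,\qquad\eps_v'\geq0,\quad\sum_v\eps'_v\leq4m\rho. $$
Thus $\hh_v(t\gamma)\leq\cH_v+p^j\eps_v'+q\eps_v$. This contradicts (\ref{extremal}) and proves the claim.

\emph{Step 3: duality.} Choose a linear functional which vanishes on $\cP$ and, for every $c\neq0$, is non-zero on
some row of $\sigma^{j-r}T_c$. Since $K$ is perfect, it sends $P$ to the left coefficient of $\sigma^{j-1}$ in
$PZ$, for some column $Z=(\psi u_1,\dots,\psi u_s)$ with $u_l\in K[[\sigma]]^g$. Then
	$$ P_xZ\equiv0\bmod\sigma^j\quad\text{for all }x,\qquad
	\sum c_lu_l\not\equiv0\bmod\sigma^r\quad\text{for all }c\neq0. $$
Let $\cU$ be the $\bF_p$-span of the $m$ entries of the $u_l$ modulo $\sigma^j$. We have
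	$$ P_xZ=\tilde\pi^{(-rn)}u(x),\qquad u(x)=\sum\sigma^{rn}a_l(\tau^r)u_l. $$
The entries of $u(x)$ modulo $\sigma^j$ lie in $\cU$. Also $u(x)\equiv\sum c_lu_l\bmod\sigma^r$, where $c$ is the
class of $x$ in $t^n\cL/t^{n-1}\cL=\bF_p^s$. So these classes span a space of dimension at most $\mu_{-rn}$, in
the notation of proposition~\ref{comb}.

It follows that each class of $\Sigma$ modulo $t^n\cL$ splits into at most $p^{\mu_{-rn}}$ classes modulo
$t^{n-1}\cL$. So the number of classes modulo $t^{j-1}\cL$ is at most $p^{2k^2(gj)^4s}=\exp(O(\ell(s)))$. By
(\ref{normalize}), each has diameter at most $(s+2)^{O(1)}\rho$. Lemma~\ref{cover} completes the proof.
\end{proof}

\section{$X\cap\Gamma$}\label{sec-main}

We return to the ultraproduct, with its hyperreal heights. Let $\Gamma\subset\bK^g$ be an ultraproduct of
$\bF_p[t]$-modules whose ranks are bounded by $s\in{}^*\mathbb{N}$. Let $X\subseteq\Ga^g$ be a closed set over
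$\bK$.

\begin{proposition}\label{key}
Let $\Sigma\subseteq X\cap\Gamma$ be hyperfinite.
\begin{enumerate}
\item If $\log|\Sigma|/(s+1)$ is infinite, then $x+B\subseteq X$ for some $x\in\Sigma$ and some algebraic subgroup
$B$ of positive dimension.
\item If $\log|\Sigma|/\ell(s)$ is infinite, then $B$ can be taken to be $\vp$-special.
\end{enumerate}
\end{proposition}

\begin{proof}
Call a number \emph{moderate} if its logarithm is $O(s+1)$ in case (1), or $O(\ell(s))$ in case (2). Call a
hyperfinite set \emph{large} if its size is not moderate. An internal partition of a large set into moderately
many parts has a large part.

Replace $X$ by a minimal closed subset which meets $\Sigma$ in a large set, and $\Sigma$ by this intersection.
Then $X$ is irreducible and every large subset of $\Sigma$ is dense in it. We discard the coordinates which are
constant on $X$. Let $H$ be the stabilizer of $X$. We may assume that $H$ is finite in case (1), and that it
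contains no non-zero $\vp$-special subgroup in case (2).

Fix a degree in which $X$ is defined, and let $I_x$ be the space of polynomials of at most that degree which
vanish on $X-x$. Put $\rho(x)=h(\vp)+\hP(I_x)$. For $\lambda\geq h(\vp)$, we have $\rho(x)=O(\lambda)$ if and only
if $X-x$ is defined over $L(\lambda)$. In particular
	\begin{equation}\label{triangle}
	\rho(x)=O\big(\rho(x')+\hh(x-x')\big).
	\end{equation}

\emph{Claim.} For each $\lambda$, the set $\{x\in\Sigma:\rho(x)\leq\lambda\}$ is a union of moderately many sets
of diameter $O(\lambda)$.

Indeed, for $x,x'$ in this set, $x-x'+H$ is the set of translations taking $X-x$ to $X-x'$. So it is defined over
$L(\lambda)$. If $H$ is finite, this proves the claim. In case (2), write $H=\ker\pi$ with $\pi$ over
$L(\lambda)\{\tau\}$. Then $h(\pi(x-x'))=O(\lambda)$. These bounds are uniform, since an internal function attains
its maximum on a hyperfinite set. If for every $j$ the congruence $\tilde\pi u\equiv0\bmod\sigma^j$ had a solution
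$u\not\equiv0\bmod\sigma$ over ${}^*\bF$, saturation would give an exact solution. This is excluded by
proposition~\ref{constant}. So (\ref{hyp}) holds with one $j_*$ in almost all factors, and the claim follows from
theorem~\ref{linear}.

Now put $\nu(x)=\lfloor\log_q\rho(x)\rfloor$.

\emph{Case A: some fibre $\nu^{-1}(n)$ is large.} By the claim, and by lemma~\ref{cover} with a small enough
infinite $M$, this fibre has a large subset of diameter $\eta=o(q^n)$. Let $x$ be one of its points. The subset is
dense in $X$, so $X-x$ is defined over $L(h(\vp)+\eta)$. Hence $q^n=O(h(\vp)+\eta)$, and so $\eta=o(h(\vp))$.
Theorem~\ref{small} applies to $X-x$ and contradicts our assumption on $H$.

\emph{Case B: no fibre is large.} Then $\nu(\Sigma)$ is large. Choose an infinite integer $M$ with
	\begin{equation}\label{choiceM}
	M^3(16pqM)^s\leq|\nu(\Sigma)|^{1/2}.
	\end{equation}
Call $n\in{}^*\bZ$ \emph{occupied} if there are $x,x'\in\Sigma$ with $q^n\leq\hh(x-x')<q^{n+1}$ and
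$n\geq\nu(x')+M$. For each occupied $n$ choose such a pair internally, and put $x_n=x-x'$ and $X_n=X-x'$. Then
$h(\vp)=o(q^n)$ and $X_n$ is defined over $L_0(q^n)$.

By lemma~\ref{cover}, the points $t^{-n}x_n\in W$ lie in at most $(16pqM)^s$ sets of diameter at most $1/M$.
Suppose one of these sets accounts for more than $M$ values of $n$, the least being $n_0$. Then
theorem~\ref{large} applies with $\xi=x_{n_0}$ and the indices $n-n_0$, and gives the conclusion.

Otherwise at most $M(16pqM)^s$ integers are occupied, and we derive a contradiction. Remove from $\nu(\Sigma)$ the
integers within $M$ of an occupied one. Divide the rest according to their class modulo $2M$ and their position
relative to the occupied integers. By (\ref{choiceM}) one part is large. Let $n_1$ be its greatest element, and
choose one point of $\Sigma$ above each of its elements. By the claim, two of these points satisfy
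$\hh(x-x')=O(q^{n_1})$, and we may assume $\nu(x)\geq\nu(x')+2M$. By (\ref{triangle}), the integer
$n=\lfloor\log_q\hh(x-x')\rfloor$ satisfies
	$$ \nu(x)-O(1)\leq n\leq n_1+O(1). $$
So $n$ is occupied. But no occupied integer lies within $M$ of the interval $[\nu(x),n_1]$.
\end{proof}

\begin{theorem}\label{main-ultra}
The set $X\cap\Gamma$ is covered by an internal family of $\exp(O(\ell(s)))$ cosets contained in $X$, which are
translates of finitely many $\vp$-special subgroups.
\end{theorem}

\begin{proof}
We use induction on $g$, for all systems at once, and then noetherian induction on $X$. We may assume $X$ is
irreducible, and it is enough to cover the points outside some proper closed subset.

Suppose first that no non-zero $\vp$-special subgroup stabilizes $X$. Let $\kappa$ be a countable algebraically
closed field of definition of $X$ and $\vp$. We claim that $(X\setminus Y)\cap\Gamma$ has $\exp(O(\ell(s)))$
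points for some proper closed $Y$ defined over $\kappa$. If not, saturation gives a hyperfinite
$\Sigma\subseteq X\cap\Gamma$, consisting of points generic over $\kappa$, with $\log|\Sigma|/\ell(s)$ infinite.
Proposition~\ref{key} gives $x+B\subseteq X$ with $x\in\Sigma$. As $B$ is defined over $\kappa$, it stabilizes
$X$, a contradiction.

Now suppose that a non-zero $\vp$-special $B$ stabilizes $X$. Take $f_{ij}$ and $e=(e_i)$ as in
proposition~\ref{endo}. For $i\notin J$, let $P_i$ generate the left ideal of polynomials $P$ with
$Pf_{ij}\in K\{\tau\}$ for all $j$, where $K=\bK$. This ideal contains $P_ie_i$, so $e_i'=P_ie_iP_i^{-1}$ is a
polynomial. We scale $P_i$ to make it monic. The map
	$$ \pi=\Big(P_ix_i-\sum_jP_if_{ij}x_j\Big)_{i\notin J} $$
is surjective, its kernel has identity component $B$, and $\pi e=e'\pi$. Let $\vp'$ consist of powers of the
$e_i'$ having a common degree.

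Since $\psi_i^{-1}e_i\psi_i\in\bF((\sigma))$, lemma~\ref{conj} shows that the series $\psi'$ attached to $\vp'$
satisfies $\psi_i'\in P_i\psi_i\bF((\sigma))$. By lemma~\ref{mono}(2), no $\vp_i'$ is defined over ${}^*\bF$. Also
$\psi'^{-1}\pi\psi$ has entries in $\bF((\sigma))$. So the preimage of a $\vp'$-special subgroup has
$\vp$-special identity component.

The ring $\bF_p[\vp_i,e_i]$ lies in $\End(e_i)$, so it is finite over $\bF_p[e_i]$. Hence $\Gamma$ lies in an
internal $\bF_p[e]$-module of rank $O(s)$. The product of the coordinate projections of the image of this module
under $\pi$ is an $\bF_p[\vp']$-module of rank $O(s)$. The set $\pi(X)$ is closed, since $\pi$ is open and
$X+\ker\pi$ is a finite union of translates $X+z$. By induction, $\pi(X)\cap\pi(\Gamma)$ has a covering of the
required kind. The preimage of each of its cosets is a union of a bounded number of $\vp$-special cosets, each
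contained in some $X+z$. Those contained in $X$ cover $X\cap\Gamma$ outside the translates $X+z\neq X$, and these
translates meet $X$ in a proper closed subset.
\end{proof}

\begin{proof}[Proof of theorems~\ref{main} and~\ref{nonlinear}]
Suppose one of the theorems fails, and choose a counterexample for each $c=1,2,\dots$. We may assume that the
ranks of the $E_i$ do not vary. Since $\Gamma$ has finite rank, we may take each $K$ to be the algebraic closure
of a finitely generated field. Fix a non-constant $a\in A$. Scale the coordinates so that $a$ acts on each $E_i$
by a monic polynomial, and let the $\vp_i$ be powers of these polynomials having a common degree. No $\vp_i$ is
defined over $\bF$, since otherwise its centralizer would be too, by lemma~\ref{conj}. The product
$\prod_i\pr_i(\Gamma)$ is an $\bF_p[\vp]$-module of rank $O(s)$ which contains $\Gamma$.

Now take the ultraproduct. The closed sets $X$ have equations of bounded degree, so they define a closed set over
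$\bK$. By proposition~\ref{endo}, each of the finitely many subgroups in theorem~\ref{main-ultra} is stable under
non-linear polynomials $e_i$ which commute with the finitely generated ring $A$. It therefore comes from special
subgroups in almost all factors. So, with one constant $c$, almost all the sets $X\cap\Gamma$ are covered by
$\exp(c\,\ell(s))$ special cosets contained in $X$. Keeping the cosets which meet $\Gamma$, we obtain a
contradiction, and theorem~\ref{main} follows.

For theorem~\ref{nonlinear}, choose in the $c$-th counterexample a finite set of more than $c^{s+1}$ points which
lie on no coset of positive dimension in $X$. The ultraproduct of these sets contradicts
proposition~\ref{key}(1).
\end{proof}

\section{Computation of a lower bound for the Carlitz module}

Let $A=\bF_q[t]$ act through $\vp(x)=\theta x+x^q$. Since
$\vp(\theta x)-\theta\vp(x)=(\theta^q-\theta)x^q$, the line $y=\theta x$ is not a submodule. By
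proposition~\ref{generic} it is not special. So for this line all the cosets in theorem~\ref{main} are points.

\begin{proof}[Proof of theorem~\ref{lower}]
Let $m=q^e$ with $e\geq1$, and put $u=\theta^{1/m}$. Let $U\subset\bF_q[u]$ be the space of polynomials of degree
less than $m$, and put
	$$ V=(u^m-u)^{-1}U,\qquad V_j=\{v^{q^j}:v\in V\}. $$
The $A$-module $\Gamma_1$ generated by $U+V$ has rank at most $2m$.

Let $0\leq j\leq e$ and $v\in V$. Division with remainder gives $u^{q^{e-j}}v=v'+w$, where $v'\in V$ and $w$ is a
polynomial of degree less than $q^{e-j}$. Raising this to the power $q^j$ shows that
	$$ \theta V_j\subseteq V_j+U. $$
We also have $v^{q^{j+1}}=\vp(v^{q^j})-\theta v^{q^j}$. By induction on $j$, the module $\Gamma_1$ contains $V_j$
and $\theta V_j$ for all $j\leq e$.

The polynomial $u^m-u$ is separable, so every non-zero element of $V_j$ has a pole, and all its poles have order
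exactly $q^j$. The sum $V_0+\dots+V_e$ is therefore direct and has $q^{m(e+1)}=(qm)^m$ elements. Each element $x$
gives a point $(x,\theta x)$ of $\Gamma_1^2$, and this module has rank at most $s=4m$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BDHS} I.~Ben Yaacov, P.~Destic, E.~Hrushovski and M.~Szachniewicz, \emph{Globally valued fields:
foundations}, preprint, 2024.

\bibitem{BNS} G.~Binyamini, D.~Novikov and F.~M. Saettone, \emph{The Pila--Zannier strategy for Drinfeld modules
and Drinfeld modular curves}, arXiv:2607.19952.

\bibitem{BG} E.~Bombieri and W.~Gubler, \emph{Heights in Diophantine geometry}, Cambridge Univ. Press, 2006.

\bibitem{BS} J.~Borger and A.~Saha, \emph{Differential characters of Drinfeld modules and de Rham cohomology},
Algebra Number Theory \textbf{13} (2019).

\bibitem{Bu92} A.~Buium, \emph{Intersections in jet spaces and a conjecture of S.~Lang}, Ann. of Math.
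\textbf{136} (1992).

\bibitem{Bu96} A.~Buium, \emph{Geometry of $p$-jets}, Duke Math. J. \textbf{82} (1996).

\bibitem{Dem} L.~Demangos, \emph{Some examples toward a Manin--Mumford conjecture for $T$-modules},
arXiv:1501.05408.

\bibitem{Den} L.~Denis, \emph{G\'eom\'etrie diophantienne sur les modules de Drinfel'd}, in: The arithmetic of
function fields, de Gruyter, 1992, 285--302.

\bibitem{DGH} V.~Dimitrov, Z.~Gao and P.~Habegger, \emph{Uniformity in Mordell--Lang for curves}, Ann. of Math.
\textbf{194} (2021), 237--298.

\bibitem{GGK} Z.~Gao, T.~Ge and L.~K\"uhne, \emph{The uniform Mordell--Lang conjecture}, arXiv:2105.15085.

\bibitem{Gh05} D.~Ghioca, \emph{The Mordell--Lang theorem for Drinfeld modules}, Int. Math. Res. Not. (2005);
arXiv:math/0410563.

\bibitem{Gh10} D.~Ghioca, \emph{Towards the full Mordell--Lang conjecture for Drinfeld modules}, Canad. Math.
Bull. \textbf{53} (2010); arXiv:math/0611476.

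\bibitem{GT} D.~Ghioca and T.~J. Tucker, \emph{A dynamical version of the Mordell--Lang conjecture for the
additive group}, Compos. Math. \textbf{144} (2008); arXiv:0704.1333.

\bibitem{Goss} D.~Goss, \emph{Basic structures of function field arithmetic}, Springer, 1996.

\bibitem{Hul} N.~Hultberg, \emph{New gap principle for semiabelian varieties using globally valued fields},
arXiv:2601.04972.

\bibitem{Kap} I.~Kaplansky, \emph{Rings with a polynomial identity}, Bull. Amer. Math. Soc. \textbf{54} (1948).

\bibitem{Kuh} L.~K\"uhne, \emph{Equidistribution in families of abelian varieties and uniformity},
arXiv:2101.10272.

\bibitem{LLY} A.~Lin, F.~Lu and J.~W. Yap, \emph{Uniform height gaps in arbitrary characteristics},
arXiv:2610.11905.

\bibitem{Man} Yu.~I. Manin, \emph{Rational points on algebraic curves over function fields}, Izv. Akad. Nauk SSSR
Ser. Mat. \textbf{27} (1963).

\bibitem{PZ} A.~Pillay and M.~Ziegler, \emph{Jet spaces of varieties over differential and difference fields},
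Selecta Math. \textbf{9} (2003).

\bibitem{Sae} F.~M. Saettone, \emph{Manin--Mumford for Anderson modules}, arXiv:2612.42891.

\bibitem{Sca} T.~Scanlon, \emph{Diophantine geometry of the torsion of a Drinfeld module}, J. Number Theory
\textbf{97} (2002).

\bibitem{Voj} P.~Vojta, \emph{Siegel's theorem in the compact case}, Ann. of Math. \textbf{133} (1991).

\bibitem{XY} J.~Xie and X.~Yuan, \emph{Geometric Bogomolov conjecture in arbitrary characteristics}, Invent. Math.
\textbf{229} (2022).

\bibitem{Zha} S.~Zhang, \emph{Positive line bundles on arithmetic varieties}, J. Amer. Math. Soc. \textbf{8}
(1995).

\bibitem{Zyw} D.~Zywina, \emph{The Sato--Tate law for Drinfeld modules}, Trans. Amer. Math. Soc. \textbf{368}
(2016); arXiv:1110.4098.

\end{thebibliography}

\end{document}
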